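\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand\cS{\mathcal S}
\newcommand\cO{\mathcal O}
\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\bP{\mathbb P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}

\title{The five smallest volumes of open surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In characteristic $0$ or $p>5$ there are exactly five log canonical surfaces with ample canonical class and $K_X^2<1/20000$. In these characteristics both upper bounds of Alexeev and Liu, $1/48983$ and $1/462$, are sharp. In characteristic $2$ we find a second surface with $K_X^2=1/48983$.
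\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We work over an algebraically closed field of characteristic $p\ge0$. A \emph{stable pair} is a normal projective log canonical surface $(X,B)$ with $B$ reduced, possibly zero, and $K_X+B$ ample. Stable pairs are the log canonical models of smooth open surfaces of general type, and $(K_X+B)^2$ is their \emph{volume}. As in \cite{AL}, let $K^2(\cS_1)$ be the smallest volume of a stable pair. Let $K^2(\cS_0)$ and $K^2_1(\cS_1)$ be the smallest volumes with $B=0$ and with $B\ne0$. These minima exist by \cite{Ale}.

\begin{question}
What are these minima, which surfaces attain them, and which volumes come next? Do the answers depend on $p$?
\end{question}

The literature contains the following.
\begin{enumerate}
\item $K^2_1(\cS_1)\le\frac1{462}$ and $K^2(\cS_1)=K^2(\cS_0)\le\frac1{48983}$, by Alexeev and Liu \cite{AL}. Their examples exist for every $p$. They suggest that the second bound may be sharp, and Totaro \cite{Tot} conjectures this.
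\item An effective lower bound of about $10^{-3.22\cdot10^{10}}$, see \cite{AM} and \cite[\S10]{AL}.
\item For $p=0$, a stable pair has volume at least $\frac1{462}$ if $B\ne0$ (Liu and Shokurov \cite[Theorem 1.4]{LS}), and at least $\frac1{825}$ if $B=0$ and $X$ is not klt (Liu and Liu \cite[Theorem 1.1]{LL23}).
\item For $p=0$, $B=0$ and Picard rank $1$, the minimum is $\frac1{6351}$ \cite{LL26}.
\end{enumerate}
We use (3) in the proof of our main result.

\begin{theorem}\label{main}
Let $p=0$ or $p>5$.
\begin{enumerate}
\item Up to isomorphism, there are exactly five stable pairs of volume less than $\frac1{20000}$. They are klt, they have $B=0$, and their volumes are
\[
\frac1{48983}<\frac1{31863}<\frac1{31075}<\frac2{57035}<\frac2{56459}.
\]
\item One has $K^2(\cS_1)=K^2(\cS_0)=\frac1{48983}$ and $K^2_1(\cS_1)=\frac1{462}$.
\end{enumerate}
\end{theorem}

The first surface is that of \cite{AL}. The fourth volume is that of a known hypersurface $X_{316}\subset\bP(158,85,61,11)$, see \cite{TW}. All five volumes occur in every characteristic, but we do not determine the minimum for $p=2,3,5$. Some restriction on $p$ is necessary in part (1):

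\begin{theorem}\label{two}
For $p=2$ there is a klt surface of Picard rank $1$ with $K_X$ ample and $K_X^2=\frac1{48983}$ which is not isomorphic to the surface of \cite{AL}.
\end{theorem}

Section~\ref{sec:method} compares the volume of $X$ with that of the complement of a pluricanonical curve, and Section~\ref{sec:remove} recovers the former from the latter. Section~\ref{sec:ex} constructs the five surfaces. Section~\ref{sec:zero} treats $p=0$, by extracting a root of a pluricanonical form of the lowest degree. Cyclic covers were used for log Enriques surfaces by Blache and Zhang \cite{Bla,Zha}, and the cover attached to a minimal complement appears in \cite{Com}. The role of K3 surfaces with automorphisms of order $11$ and $13$ was noticed in \cite{LS,LL23}.

The covering argument needs Hodge theory, and for $p=11,13$ the relevant covers are inseparable. So in Sections~\ref{sec:half} and \ref{sec:rank1} we show instead that surfaces of small volume lift to characteristic $0$. We borrow from Palka \cite{Pal} the idea of running the minimal model program with half of the boundary. Its relation to unobstructedness appears, for complex $\bQ$-homology planes, in \cite{Pel}. Section~\ref{sec:two} proves Theorem~\ref{two}.

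\section{The method: adding a canonical curve to the boundary}\label{sec:method}

We use the minimal model program and abundance for log surfaces \cite{Tan}, and the local classification and adjunction of \cite[\S3.3]{Kol13}. These hold for all $p$. Weil divisors are pulled back and intersected in the sense of Mumford. The log discrepancy of a divisor $F$ is denoted by $A(F;X,B)$.

For a stable pair $(X,B)$, let $v$ be its volume and $\pi\colon S\to X$ its minimal log resolution. Let $E=\sum E_i$ be the sum of the strict transform of $B$ and the exceptional curves. Write
\[
P=\pi^*(K_X+B)=K_S+\Delta,\qquad \Delta=\sum b_iE_i,\quad 0\le b_i\le1 .
\]
If $E_i$ is exceptional, then $(K_S+b_iE_i)E_i\le PE_i=0$, that is,
\begin{equation}\label{eq:b}
(1-b_i)(-E_i^2)\le 2-2g(E_i).
\end{equation}

For a component $B_i$ of $B$ of geometric genus $g$, adjunction gives
\[
\epsilon_i:=(K_X+B)B_i=2g-2+\sum_j\Big(1-\frac1{n_j}\Big),\qquad n_j\in\{2,3,\dots,\infty\}.
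\]
We call $(n_1,n_2,\dots)$ the \emph{type} of $B_i$. The entries $\infty$ come from branches at non-plt points. A finite entry $n$ comes from a plt cyclic quotient point. Its local class group is $\bZ/n$, and each of $B$ and $K_X+B$ generates it. Since $\epsilon_i>0$, we have the following.
\begin{itemize}
\item Either $g=0$, the type is $(2,3,7)$ and $\epsilon_i=\frac1{42}$, or $\epsilon_i\ge\frac1{24}$.
\item If $\epsilon_i<\frac12$, then $g=0$ and the type has three or four finite entries, or two finite entries and one $\infty$.
\item If $\epsilon_i<\frac14$, then the type is a finite triple, or it is $(2,2,2,3)$ or $(2,3,\infty)$ and $\epsilon_i=\frac16$.
\end{itemize}

Now let $B=0$. Suppose that $K_X\equiv\Gamma$, where $\Gamma\ge0$ is a $\bQ$-divisor whose nonzero coefficients are at least $1/m$. Put
\[
a(F)=A(F;X,0)+\ord_F\Gamma .
\]
Let $(X',B')$ be the log canonical model of the open surface $X\setminus(\Sing X\cup\Supp\Gamma)$, and let $V$ be its volume. The next lemma is in the spirit of Koll\'ar's estimates \cite{Kol94}.

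\begin{lemma}\label{lem:V}
\begin{enumerate}
\item The curve $B'$ is nonempty and connected, $X'\setminus B'=X\setminus\Supp\Gamma$, and $K_{X'}+B'\equiv\sum a(B'_i)B'_i$. Thus $V=\sum a(B_i')\epsilon_i$.
\item $V\le(m+1)^2v$. So if $a(F)\ge a$ for all $F$, then $v\ge\dfrac a{42(m+1)^2}$.
\item If all components of $B'$ are exceptional over $X$, then $V\le(m+1)(1+\frac56m)v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\colon\widehat X\to X$ be a log resolution of $(X,\Gamma)$ which is an isomorphism over our open surface, and let $G$ be the reduced complement. Then $K_{\widehat X}+G\equiv\sum a(G_i)G_i$. The positive part $P'$ of this effective divisor is its largest nef subdivisor, so $P'\ge f^*\Gamma$. Hence $P'$ is positive on every curve not contained in $G$. The support of $f^*\Gamma$ is one connected component of $G$. The others are negative definite, so $P'$ vanishes on them. This gives (1).

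We have $P'\cdot f^*\Gamma\le(K_X+\Gamma_{\rm red})K_X\le(m+1)v$. So (2) follows from the Hodge index theorem.

For (3), let $W\to X$ be the relative log canonical model of $(\widehat X,G)$. Let $F=\sum F_i$ be its exceptional divisor and $C$ the strict transform of $\Gamma_{\rm red}$. All components of $B'$ are among the $F_i$. Suppose that $C$ meets $F_i$ in $u$ points. Each contributes at most $1$ to $CF_i$ and gives an entry $\infty$ in the type of $F_i$. So the positive number $(K_W+F+C)F_i$ is at least $u/6\ge CF_i/6$. Therefore $K_W+F+\frac56C$ is nef over $X$, and the negativity lemma gives
\[
A(F_i;X,0)\le\tfrac56\ord_{F_i}\Gamma_{\rm red}\le\tfrac56m\ord_{F_i}\Gamma .
\]
By (1), $V\le(1+\frac56m)P'\cdot f^*\Gamma$.
\end{proof}

\begin{lemma}\label{lem:rat}
If $X$ is not rational, then $v\ge\frac1{7098}$. If in addition $B\ne0$, then $v\ge\frac1{42}$.
\end{lemma}

\begin{proof}
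If $S$ is not ruled, then $|12K_S|\ne\emptyset$, see \cite{CL}. For $B\neq0$ we get $v\ge P\Delta\ge\frac1{42}$. For $B=0$, apply Lemma~\ref{lem:V}(2) with $m=12$ and $a=1$.

Let $S$ be ruled over an irrational curve, and let $H$ be the horizontal part of $E$. Its components are irrational, so $H\le\Delta$ by \eqref{eq:b}, and $K_S+H$ is nonnegative on them. It is positive on a general fiber. So the $(K_S+H)$-minimal model program only contracts $(-1)$-curves disjoint from $H$. It gives $K_S+H=L+R$ with $L\not\equiv0$ nef and Cartier, $R\ge0$ and $LR=0$. Then
\[
v\ge PL=L^2+(\Delta-H)L>0 .
\]
If $L^2>0$, then $v\ge1$. Otherwise some vertical $E_i$ has $LE_i\ge1$. It is not in $R$, so $(K_S+H)E_i\ge\max(1,-E_i^2-2)$. Either $b_i=1$, or $PE_i=0$ and $b_i(-E_i^2)\ge(K_S+H)E_i$. In both cases $v\ge b_i\ge\frac13$.
\end{proof}

\section{Removing the boundary again}\label{sec:remove}

Let $(X',B')$ be a projective plt pair in which $B'$ is a rational curve of type $(n_1,n_2,n_3)$, with $\epsilon=1-\sum1/n_i>0$. Assume $K_{X'}+(1-t)B'\equiv0$ with $0<t<1$, so that $B'^2=\epsilon/t$. Put $a(F)=A(F;X',(1-t)B')$.

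A divisor $C$ over a point of $B'$ with $A(C;X',B')<1$ is toric over one of the three singular points. Let $n$ be the order of that point, and let $T$ be the curve of its minimal resolution that meets $B'$. In the toric lattice, $C$ is a primitive vector $lB'+jT$ with $1\le j<n$, and $A(C;X',B')=j/n$. On the surface which extracts only $C$, it meets the strict transform of $B'$ with intersection number $1/j$.

\begin{lemma}\label{lem:formula}
Let $h\colon Y\to X'$ extract some curves $C$ over points of $B'$, with $a(C)=1+d_C/m$ and $d_C>0$. Let $Y\to X$ contract the strict transform $B_Y$ of $B'$ to a klt point. Assume that $K_X$ is nef and positive on each $C$. Then each $C$ is toric as above. Put $\lambda_C=(1-j_C/n_C)/d_C$. There is a number $\lambda>0$ such that
\begin{equation}\label{eq:lambda}
\lambda_C-\frac{j_C\epsilon}{d_C}\le\lambda<\lambda_C\ \text{ for all }C,
\qquad
K_X^2\ge\frac{\epsilon t}{(1+m\lambda)(1+m\max\lambda_C)} .
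\end{equation}
If there is only one curve $C$, both weak inequalities are equalities.
\end{lemma}

\begin{proof}
The pullback of $K_X$ to $Y$ is $P\equiv sB_Y+\sum\frac{d_C}mC$, where $s>0$ and $t-s=A(B_Y;X,0)>0$. Define $\lambda$ by $s=t/(1+m\lambda)$. With $o_C=\ord_CB'$ we have
\[
P\equiv s\,h^*B'-\sum\Big(so_C-\frac{d_C}m\Big)C .
\]
Since $P$ is $h$-ample, $so_C>d_C/m$. So $A(C;X',B')=1+d_C/m-to_C<1$, and $C$ is toric. It follows that
\[
to_C=\frac{d_C}m(1+m\lambda_C),\qquad so_C-\frac{d_C}m=d_C\frac{\lambda_C-\lambda}{1+m\lambda}.
\]
Hence $\lambda<\lambda_C$. Push $P$ forward to the surface that extracts only $C$, and intersect with the strict transform of $B'$. The result is nonnegative, and it is zero if $C$ is the only curve. As $sB'^2=\epsilon/(1+m\lambda)$, this is the lower bound for $\lambda$. Finally,
\[
K_X^2=\sum\frac{to_C}{1+m\lambda_C}\,PC\qquad\text{and}\qquad\sum o_C\,PC=P\cdot h^*B'=\frac\epsilon{1+m\lambda}.\qedhere
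\]
\end{proof}

The main case is $t=1/m$, with a single curve $C$ over the point of order $n$, and $j_C=d_C=1$. Then
\[
K_X^2=\frac{\epsilon}{m\big(1+m(1-\frac1n)\big)\big(1+m(1-\frac1n-\epsilon)\big)} .
\]
We need the following values.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|ll|ll}
m&\text{type}&n&K_X^2&n&K_X^2\\\hline
11&(2,3,7)&7&\mathbf{1/48983}&3&\mathbf{1/31075}\\
11&(2,3,8)&8&\mathbf{2/57035}&3&1/17325\\
13&(2,4,5)&5&\mathbf{1/31863}&4&\mathbf{2/56459}\\
11&(2,4,5)&5&1/19943&4&2/35409
\end{array}
\end{equation}

\section{Examples with weights $(1,2,3,5)$ and $(1,3,4,5)$}\label{sec:ex}

We use the construction of \cite[\S\S2--3]{AL}. Give four general lines $L_i\subset\bP^2$ weights $w_i$ with sum $m$. Blow up nodes of the configuration repeatedly, giving each new curve the sum of the two weights at its center. A curve of weight $w$ then has log discrepancy $w/m$ for the Calabi--Yau pair $(\bP^2,\sum(1-w_i/m)L_i)$.

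Take the weights $(1,2,3,5)$ in the first two rows below and $(1,3,4,5)$ in the third. Each row lists the weights along the chains that join four pairs of lines. The other two nodes are not blown up.
\[
\begin{array}{c|llll}
m=11&(1,6,11,5)&(1,4,11,7,3)&(2,5,8,11,3)&(2,11,9,7,5)\\
m=11&(1,6,11,5)&(1,4,11,7,3)&(3,11,8,5)&(2,11,9,7,5)\\
m=13&(1,7,13,6,5)&(3,13,10,7,4)&(3,8,13,5)&(4,13,9,5)
\end{array}
\]
Contract all these curves except the line $B'$ of weight $1$ and the curves of weight $m$. Writing $[e_1,\dots,e_k]$ for a chain with self-intersections $-e_i$, we contract the following.
\[
\begin{array}{l|c|l}
\text{chains meeting }B'&\text{type of }B'&\text{other chain}\\\hline
{}[2],\ [3],\ [3,2,2]&(2,3,7)&[2,4,2,2,2]\\
{}[2],\ [3],\ [2,3,2]&(2,3,8)&[2,2,3,2]\\
{}[2],\ [2,2,2],\ [3,2]&(2,4,5)&[3,3,2]
\end{array}
\]
We obtain three pairs $(X',B')$ as in Section~\ref{sec:remove}, with $t=1/m$.

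Choose a singular point on $B'$, of order $n$. On the resolution, keep blowing up the corresponding node on $B'$ until a curve $C$ of weight $m+1$ appears. It has $j_C=d_C=1$. Let $Y\to X'$ extract $C$. Then $B_Y^2=m\epsilon-1-m(1-\frac1n)<0$. The curve $B_Y$ and its two remaining chains form a single chain, so $B_Y$ contracts to a klt point of a projective surface $X$. There $K_X\equiv C/m$, and $C$ is nef and big because $B'$ is. The canonical models of these surfaces realize the first three rows of \eqref{eq:table}, for every $p$.

\section{Lower bound in characteristic $0$}\label{sec:zero}

We may assume that the ground field is $\bC$. In this section $X$ is a rational klt surface with $K_X$ ample. Let $m$ be the least positive integer with $H^0(mK_X)\ne0$. Choose a nonzero section $\omega$, with divisor $D$. We use the notation of Lemma~\ref{lem:V} for $\Gamma=D/m$. All the numbers $a(F)$ are then positive multiples of $1/m$.

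Let $U=X\setminus(\Sing X\cup\Supp D)$. Let $Z^\circ\to U$ be the \'etale $\mu_m$-cover on which $\omega=\eta^m$ for a $2$-form $\eta$. It is connected, since otherwise $\omega$ would be a power of a form of lower degree. The group acts on $\eta$ by a faithful character $\chi$.

Let $Z$ be a smooth equivariant compactification with simple normal crossing boundary $G$. On a divisor over $F$ with ramification index $i$, the form $\eta$ has order $ia(F)-1\ge0$. So $\eta$ is regular on $Z$ and has no zeros on $Z^\circ$. Hence $Z^\circ$ is an open subset of the minimal model $Z_0$ of $Z$. Put $G_0=Z_0\setminus Z^\circ$.

A subscript $\psi$ denotes the multiplicity of a character $\psi$ of $\mu_m$, and $e$ is the topological Euler characteristic. As the action on $Z^\circ$ is free,
\begin{equation}\label{eq:euler}
e(Z_0)_\psi=e(U)+e(G_0)_\psi\quad\text{for all }\psi .
\end{equation}

\begin{proposition}\label{prop:21}
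One has $m\le21$.
\end{proposition}

\begin{proof}
Assume $m>12$, so that Euler's function satisfies $\phi(m)>4$. Let $\xi\in H^0(K_Z+G)$ have character $\chi^i$ with $2\le i\le m-1$. Then $\xi\eta^{m-i}$ descends to an $l$-canonical form on $U$, where $2\le l=m-i+1<m$. Along a component $C$ of $D$ its order is at least $(l-1)a(C)-l>-1$. So it lies in $H^0(lK_X)=0$. Thus only $1$ and $\chi$ occur in $H^0(K_Z+G)$. Since $X$ is rational, only $\chi$ occurs in $H^0(K_Z)$.

The residue sequence and duality now give $h^1(\cO_G)_\psi\le h^1(\cO_Z)_\psi$ for $\psi\ne1,\chi^{\pm1}$. As $H^1(G,\mathbb R)$ injects into $H^1(\cO_G)$, we get $h^1(G)_\psi\le h^1(Z)_\psi$ for these $\psi$. Both representations are defined over $\bQ$, so this holds for $\chi^{\pm1}$ too. On the other hand, $G$ supports a nef and big divisor, so $H^1(Z)\to H^1(G)$ is injective. Therefore
\[
h^1(G_0)_\psi=h^1(G)_\psi=h^1(Z)_\psi\quad\text{for all }\psi\ne1 .
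\]

Write $p_g$ and $q$ for the invariants of $Z$, and put $r=h^1(Z)_\chi$. Then $2q\ge r\phi(m)$, so $q\ge3r$. Also $e(Z_0)_\chi\ge p_g-2r$. The representations $H^0(G_0)$ and $H^2(G_0)$ are permutation representations, so every character occurs in them at least as often as $\chi$. Comparing \eqref{eq:euler} for $\psi$ and for $\chi$ gives
\[
e(Z_0)_\psi\ge p_g-r-h^1(Z)_\psi\quad\text{for }\psi\ne1 .
\]
Moreover $e(Z_0)_1=2+h^2(Z_0)_1\ge3$. Sum over $\psi$ and use Noether's formula:
\[
12(1-q+p_g)-K_{Z_0}^2\ge3+(m-1)(p_g-r)-2q .
\]
Hence $(m-13)(p_g-r)\le9+12r-10q\le9-6q$. We have $p_g>r$, because $p_g\ge1$ and $p_g\ge q-1\ge3r-1$. So $m\le22$.

If $m=22$, then equality holds throughout: $q=0$, $p_g=1$, $K_{Z_0}^2=0$, and each character occurs once in $H^2(Z_0)$. The invariant classes are multiples of an ample class. So $K_{Z_0}\equiv0$, and $Z_0$ is a K3 surface. The involution in $\mu_{22}$ sends $\eta$ to $-\eta$, so its fixed locus is a smooth curve $F$. The Lefschetz formula gives $-F^2=e(F)=2$. This is impossible, since the class of $F$ is invariant.
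\end{proof}

\begin{proposition}\label{prop:list}
If $v<\frac1{20000}$, then $B'$ is an irreducible rational curve, exceptional over $X$. With $t=a(B')$, one of the following holds:
\begin{enumerate}
\item $m=11$, $t=\frac1{11}$, and the type is $(2,3,7)$, $(2,3,8)$ or $(2,4,5)$;
\item $m=13$, $t=\frac1{13}$, and the type is $(2,4,5)$ or $(3,3,4)$;
\item $m=19$, $t=\frac2{19}$, and the type is $(3,3,5)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: bounds.} Lemma~\ref{lem:V}(2) with $a=1/m$ gives $v\ge\frac1{18816}$ if $m\le7$. So $8\le m\le21$, and $V\le22^2v<\frac1{24}$.

Suppose that a component $B_i'$ is a curve on $X$. Then $a(B_i')>1$, so $\epsilon_i<\frac1{24}$. Its type is therefore $(2,3,7)$, and $B'=B_i'$. But then $\frac1{42}=a(B')B'^2$ with $42B'^2\in\bZ$, a contradiction. So Lemma~\ref{lem:V}(3) applies and gives $mV<m(m+1)(5m+6)/120000$. This bound increases with $m$. Rounded up, its values include the following.
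\begin{equation}\label{eq:bound}
\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|cccccccccc}
m&9&11&13&14&15&17&18&19&20&21\\\hline
mV<&.039&.068&.108&.133&.162&.233&.274&.320&.371&.428
\end{array}
\end{equation}

\emph{Step 2: the cover.} The log canonical model $(Z',H)$ of $Z^\circ$ is a finite crepant cover of $(X',B')$. Let $k_i-1$ be the order of $\eta$ along the component $H_i$. Then $K_{Z'}+H\sim\sum k_iH_i$. With $\epsilon_i$ now computed on $Z'$,
\[
\sum k_i\epsilon_i=mV<\tfrac37 .
\]
So $H$ is a smooth rational curve, or it consists of two such curves meeting once, both with $k_i=1$.

Suppose that $H$ is irreducible, and let $\mu_{m'}$ be the subgroup fixing it pointwise. Then $t=k/m'$, and $\mu_m/\mu_{m'}$ permutes the special points of $H$ faithfully. We claim that
\begin{equation}\label{eq:coprime}
\text{every finite entry $n$ of the type of $H$ is prime to $k$ and to $m'$.}
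\end{equation}
Indeed, $kH\sim K_{Z'}+H$ generates the local class group $\bZ/n$. Next, the image of $H$ in $Z'/\mu_{m'}$ has the same type as $H$, by adjunction. Pullback is an isomorphism of local class groups, since it preserves the log canonical class. So $m'H$ is a generator too.

\emph{Step 3: $H$ is irreducible and $k\ge2$.} Here $k\epsilon<\frac37$, so by \eqref{eq:coprime} the type is a finite triple. Since $\epsilon=kH^2$, the number $k$ divides $\epsilon n_1n_2n_3$.

For $k=2$, the triples prime to $k$ with $k\epsilon<\frac37$ are $(3,3,5)$ and $(3,3,7)$. For $k=3$ they are $(2,4,5)$, $(2,4,7)$, $(2,4,8)$, $(2,5,5)$, and only $(2,4,7)$ satisfies the divisibility. For $k=4$ there are none. For $k\ge5$ the triple is $(2,4,5)$, $(2,4,6)$, $(3,3,4)$ or $(2,3,n)$ with $n\le12$, and the conditions leave only $(2,3,11)$ with $k=5$.

In these four cases $mV=\frac4{15},\frac8{21},\frac9{28},\frac{25}{66}$ respectively. By \eqref{eq:bound}, $m\ge18$, $21$, $20$, $21$ respectively. As $m'$ is $m$ or $m/2$, condition \eqref{eq:coprime} leaves only case (3).

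\emph{Step 4: all $k_i=1$.} Now $K_{Z'}\sim0$ and $Z'$ is klt. So $Z'$ has Du Val singularities and its minimal resolution is $Z_0$. This is a K3 surface, as it contains a rational curve. The preimage of $H$ is a tree of $(-2)$-curves, say $c$ of them. It is not negative semidefinite, so $c\ge6$. It has at most four ends, so each of its curves has a nontrivial stabilizer.

Every connected component of $G_0$ is a point or a tree of rational curves. So $e(G_0)$ counts the connected components and the curves of $G_0$, and $e(G_0)_\chi$ counts their free orbits. By \eqref{eq:euler},
\[
24\ge m\,h^2(Z_0)_\chi+1+c,\qquad\text{and hence}\qquad c\le23-m .
\]
If $m$ is prime, $c=23-m$, and $H$ is irreducible with all $n_j$ finite, then
\begin{equation}\label{eq:square}
m\,\epsilon\prod n_j\ \text{ is a square.}
\end{equation}
Indeed, the $c$ curves have discriminant $\pm\epsilon\prod n_j$, and they then span the invariant part of $H^2(Z_0,\bQ)$. On the orthogonal complement, a generator $\tau$ of $\mu_m$ has each primitive $m$-th root of unity as a simple eigenvalue. So $\tau-\tau^{-1}$ is skew-adjoint with determinant $m$. An alternating form has square discriminant, and $H^2(Z_0,\bZ)$ is unimodular, so \eqref{eq:square} follows.

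Suppose that $H$ is reducible or that its type is not a finite triple. Then $mV\ge\frac16$, so $m\ge16$, while $c\ge6$ gives $m\le17$. So $mV<\frac14$, and $H$ is irreducible of type $(2,2,2,3)$ or $(2,3,\infty)$. For $m=16$ this contradicts \eqref{eq:coprime}. For $m=17$ we have $c=6$, so the type is $(2,2,2,3)$, contrary to \eqref{eq:square}.

Thus the type is a finite triple, and $c=n_1+n_2+n_3-2\ge8$. So $m\le15$ and $\epsilon=mV<\frac16$. The type is not $(3,3,5)$, since this would give $m\le14$ and $\epsilon=\frac2{15}>.133$. Hence some entry is even, and $m'$ is odd.

If $m'\ne m$, then $m=2m'$. The involution in $\mu_m$ exchanges two special points of $H$, so it fixes a nonspecial point. Since it sends $\eta$ to $-\eta$, it fixes a curve other than $H$ through that point. This contradicts the freeness of the action on $Z^\circ$. So $m=m'$ is odd, and $B'$ has the same type as $H$.

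For $m=9$ the type would be $(2,3,7)$, and for $m=15$ it would be $(3,3,4)$. Both contradict \eqref{eq:coprime}. For $m=11$ and $13$, the bounds on $\epsilon$ and $c$ allow the types in (1) and (2) and four more: $(2,3,9)$ with $m=11$, and $(2,3,7)$, $(2,4,6)$, $(2,5,5)$ with $m=13$. These four have $c=23-m$ and $\epsilon\prod n_j=3,1,4,5$, contrary to \eqref{eq:square}.
\end{proof}

\begin{lemma}\label{lem:unique}
For each of the first three rows of \eqref{eq:table}, the pair $(X',B')$ is unique up to isomorphism.
\end{lemma}

\begin{proof}
Let $L=K_{X'}+B'$ and $R=\bigoplus H^0(X',lL)$. The form $\omega$ gives an element $w\in R_m$ with divisor $B'$. The surface $X'$ is klt and $-K_{X'}\equiv(m-1)L$. So $H^1(X',lL)=0$ for all $l\in\bZ$, by Kawamata--Viehweg vanishing and duality. Hence $R/wR$ is the canonical ring of the orbifold curve $B'$. By \cite{Dol}, this ring is $\bC[x,y,z]/(f)$, as follows.
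\[
\begin{array}{c|c|l|c|c}
\text{type}&\deg(x,y,z)&f&\deg w&u\\\hline
(2,3,7)&(21,14,6)&x^2+y^3+z^7&11&yzw^2\\
(2,3,8)&(15,8,6)&x^2+y^3z+z^5&11&yw^2\\
(2,4,5)&(15,10,4)&x^2+y^3+yz^5&13&zw^2
\end{array}
\]
Here $u$ is the only monomial of degree $\deg f$ that involves $w$. So $R=\bC[x,y,z,w]/(f+\alpha u)$. If $\alpha=0$, then $X'$ is not klt at $x=y=z=0$. So we can rescale $w$ to make $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $p=0$]
Let $(X,B)$ be stable with $v<\frac1{20000}$. By the results of \cite{LS,LL23} quoted in the Introduction, $B=0$ and $X$ is klt. By Lemma~\ref{lem:rat}, $X$ is rational. So Proposition~\ref{prop:list} applies.

Apply Lemma~\ref{lem:formula} to the normalized graph $Y$ of $X\dashrightarrow X'$. The curves $C$ are the components of $D$, and the $d_C$ are their multiplicities. Let $C_0$ maximize $\lambda_C$. Then
\[
v>\epsilon t/(1+m\lambda_{C_0})^2 .
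\]
For the types $(3,3,4)$ and $(3,3,5)$ we have $\lambda_{C_0}\le\frac34$ and $\lambda_{C_0}\le\frac45$, which gives $v>\frac1{18700}$. So we are in a row of \eqref{eq:table}. There $\lambda_{C_0}\le\frac12$ would give $v>\frac1{19520}$. Thus $\lambda_{C_0}>\frac12$.

Consider any $C=lB'+jT$ with $\lambda_C>\frac12$. It has $d_C=1$ and $j<n/2$. Since $m+1=l+j\cdot ma(T)$ and $\gcd(l,j)=1$, the number $j$ is prime to $m+1$. In every row this forces $j=1$. So $C$ is determined by $n$, with $n\ge3$ and $\lambda_C=1-\frac1n$.

By \eqref{eq:lambda}, every component $C$ of $D$ has $\lambda_C>\lambda_{C_0}-\epsilon>\frac12$. So it is of the kind just described, and $1/n_{C_0}\le1/n_C<1/n_{C_0}+\epsilon$. In every row this implies $C=C_0$. Hence $v$ is one of the values in \eqref{eq:table}, and so one of the five in bold. It determines the row and $n$, and by Lemma~\ref{lem:unique} it determines $X$. Existence was shown in Section~\ref{sec:ex}. Part (2) follows from part (1) and \cite{AL,LS}.
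\end{proof}

\section{Half of the boundary}\label{sec:half}

We return to the notation $S,E,P,\Delta$ of Section~\ref{sec:method}.

\begin{theorem}\label{thm:lift}
Let $p>5$. Let $(X,B)$ be a stable pair with $v<\frac1{19600}$, or with $B\ne0$ and $v<\frac1{98}$. Then $S$ is rational and $H^2(S,T_S(-\log E))=0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} for $p>5$, given Theorem~\ref{thm:lift}]
For a pair as in Theorem~\ref{thm:lift}, both $H^2(T_S(-\log E))$ and $H^2(\cO_S)$ vanish. So $(S,E)$ lifts to a projective log smooth pair $(\mathbf S,\mathbf E)$ over the Witt ring, see \cite[\S2]{KN}. The divisor $P$ lifts, and it is nef on the generic fiber. So the Zariski decomposition $K_S+E=P+(E-\Delta)$ lifts too. The log canonical model of the generic fiber therefore has volume $v$, and it has a nonzero boundary exactly when $B\ne0$.

By the case $p=0$, we get $v\ge\frac1{462}$ if $B\ne0$. If $v<\frac1{20000}$, then $v$ is one of the five values and all $b_i<1$, so $X$ is klt. Existence was shown in Section~\ref{sec:ex} and in \cite{AL}.

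For uniqueness, let $X_1$ and $X_2$ have the same volume $v<\frac1{20000}$. After a finite extension of the base, the generic fibers of their lifts have isomorphic log canonical models. Use this to identify their log pluricanonical forms. The pair $(\mathbf S_1,\mathbf E_1+S_1)$ has simple normal crossings. So a log pluricanonical form on $(\mathbf S_1,\mathbf E_1)$ is regular along the reduced special fiber $S_2$, and conversely. Thus the modules $H^0(\mathbf S_i,l(K_{\mathbf S_i}+\mathbf E_i))$ for $i=1,2$ coincide. For large and divisible $l$ their reductions are $H^0(X_i,lK_{X_i})$, because $H^1(S_i,lP_i)=H^1(X_i,lK_{X_i})=0$. Hence $X_1\simeq X_2$.
\end{proof}

We now prove Theorem~\ref{thm:lift}. By Lemma~\ref{lem:rat}, $S$ is rational. Run the $(K_S+\frac12E)$-minimal model program $\varphi\colon S\to Y$, and put
\[
\Lambda=\varphi_*E,\qquad M=2K_Y+\Lambda .
\]
Every divisor $F$ exceptional over $Y$ has $A(F;Y,\frac12\Lambda)>\frac12$. If moreover $F$ is a curve on $S$ not contained in $E$, then $A(F;Y,\frac12\Lambda)>1$. In particular, $\Lambda$ has at most double points on the smooth locus of $Y$.

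\begin{lemma}\label{lem:local}
A singular point of $Y$ on $\Lambda$ is an $A_{n-1}$-point, and on its minimal resolution $\Lambda$ meets the chain once, transversally, at an end curve. A singular point outside $\Lambda$ is Du Val, or it has type $[3,2,\dots,2]$ and odd order $r\ge3$.
\end{lemma}

\begin{proof}
On the minimal resolution, give each exceptional curve $T_i$ the \emph{charge} $-T_i^2-2+\widetilde\Lambda T_i\ge0$. We must show that the total charge is $0$, or that it is $1$ and the graph is a chain starting at the charged curve.

Otherwise there is a subchain $R$ such that each of its two ends has a unit of charge or two neighbors outside $R$. If $R$ is a single curve, we mean that it has two units of charge, or one unit and two neighbors. Let $\Theta$ be $\frac12R$ plus $\frac14$ times the sum of the neighbors of $R$. Then $K+\frac12\widetilde\Lambda+\Theta$ is nonnegative on each component of $\Theta$. By the negativity lemma, the curves of $R$ have log discrepancy at most $\frac12$, a contradiction.
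\end{proof}

Noether's formula on the minimal resolution reads
\begin{equation}\label{eq:noether}
K_Y^2+\rho(Y)+\sum_{y\in\Sing Y}\gamma_y=10,
\end{equation}
where $\gamma_y$ is the invariant of \cite[\S4]{LS}. For a Du Val point it is the rank. For $[3,2,\dots,2]$ it is
\[
\gamma(r)=\frac{(r-1)^2}{2r}=\frac23,\ \frac85,\ \frac{18}7,\ \frac{32}9,\ \frac{50}{11},\ \frac{72}{13},\ \dots\quad\text{for }r=3,5,7,\dots
\]
For a curve $L\le\Lambda$, put $\sigma_L=\sum(1-1/n)$, summed over the singular points of $Y$ on $L$. Then $K_YL\in\bZ$ and $ML\equiv\sigma_L\pmod\bZ$.

\begin{lemma}\label{lem:compare}
Let $0\le\Theta\le\Lambda$ be a $\bQ$-divisor with $K_Y+\Theta$ nef. Assume that $A(F;Y,\Theta)\ge a>0$ for all $F$, and that $A(F;Y,\Theta)\ge1$ for all curves $F$ on $S$ not contained in $E$.
\begin{enumerate}
\item One has $v\ge(K_Y+\Theta)^2$. If $B\ne0$, then $v\ge a/42$.
\item If $B=0$, $K_Y+\Theta\equiv0$, and $m(K_Y+\Theta)$ is Cartier near $\Lambda$, then $v\ge\dfrac a{42(m+1)^2}$.
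\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi^*(K_Y+\Theta)=K_S+\Theta_S$. Then $\Theta_S\le(1-a)E$. This gives the first inequality, and also $v=P(K_S+E)\ge aPE$.

In (2), put $\Gamma=-\pi_*\Theta_S\ge0$. Then $K_X\equiv\Gamma$ and $a(F)=A(F;Y,\Theta)$. The nef divisor $\pi^*\Gamma$ is supported on $E$ and the $\varphi$-exceptional curves. So it has no components over points outside $\Lambda$, and $m\Gamma$ is integral. Apply Lemma~\ref{lem:V}(2).
\end{proof}

\begin{proposition}
Under the assumptions of Theorem~\ref{thm:lift}, $M$ is not nef.
\end{proposition}

\begin{proof}
Suppose that it is. Lemma~\ref{lem:compare}(1) with $\Theta=\frac12\Lambda$ gives $B=0$ and $v\ge M^2/4$. By the negativity lemma, $\Xi=P-\frac12\varphi^*M$ is effective. Its coefficient along a component $L$ of $\Lambda$ is $b_L-\frac12$. So
\begin{equation}\label{eq:PM}
2v\ge P\cdot\varphi^*M=\tfrac12M^2+\sum_L(b_L-\tfrac12)ML .
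\end{equation}
Let $-e$ be the self-intersection of $L$ on $S$. If $e\ge5$, then $b_L-\frac12\ge\frac1{10}$ by \eqref{eq:b}. If $e\le4$, then $\Xi L=-\frac12ML$ gives $b_L-\frac12\ge\frac18ML$. Since $v<\frac1{19600}$, we get $ML<\frac1{35}$ for all $L$.

Hence the integer $K_YL=ML-(K_Y+\Lambda)L$ is at most $2$. If it is positive, then $\Lambda L<0$. The components with $\Lambda L<0$ have a negative definite intersection matrix, so there are at most $\rho(Y)-1$ of them. Thus $K_Y\Lambda\le2\rho(Y)-2$. Now use the identity
\begin{equation}\label{eq:M2}
M^2=M\Lambda+4K_Y^2+2K_Y\Lambda
\end{equation}
and \eqref{eq:noether}. They give $\sum\gamma_y\le9+\frac14M\Lambda$.

Suppose that $\nu>0$ components have $ML>0$. On each of them the orders $n$ have least common multiple greater than $35$, which requires $\sum(n-1)\ge9$. So $9\nu\le\sum\gamma_y<9+\nu/140$. Hence $\nu=1$, all singular points of $Y$ lie on that component $L$, and $\sum(n-1)=9$. Then $ML\ge\frac1{60}$, and $M^2\equiv ML\pmod\bZ$ by \eqref{eq:M2}. This gives $v\ge\frac1{240}$, a contradiction.

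So $M\Lambda=0$ and $\sum\gamma_y\le9$. The least common multiple $R$ of the orders $r$ is then at most $5\cdot7\cdot11$. By \eqref{eq:M2}, $M^2/4\in\frac1{2R}\bZ$. So $M^2=0$, as otherwise $v\ge\frac1{770}$. By \eqref{eq:PM} and the Hodge index theorem, $M\equiv0$.

On each component $\sigma_L$ is an integer, and in total $\sum(n-1)\le9$. So apart from pairs $(2,2)$, the orders $n$ form at most one of the collections $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. Lemma~\ref{lem:compare}(2) applies with $a=\frac12$ and $m=8$ or $12$. It gives $v\ge\frac1{14196}$, a contradiction.
\end{proof}

Thus $Y$ is a Mori fiber space. Assume from now on, for a contradiction, that $H^2(T_S(-\log E))\ne0$. By duality there is a nonzero section
\[
\theta\in H^0\big(\Omega^1_S(\log E)\otimes\cO(K_S)\big)=H^0\big(T_S(-\log E)\otimes\cO(2K_S+E)\big).
\]
Suppose that $Y$ is fibered over a curve, with general fiber $F\simeq\bP^1$. Then $h=EF\le3<p$, so $E$ meets $F$ transversally. On $F$, the last bundle is an extension of $\cO(h-4)$ by $\cO(-2)$, which has no sections. So only the case $\rho(Y)=1$ remains.

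\section{The case of Picard rank $1$}\label{sec:rank1}

Here $-M$ and $K_Y+\Lambda$ are ample. Put $\kappa=K_Y^2$. For a curve $L\le\Lambda$, let $g_L$ be its arithmetic genus, and define the integers $d_L=-K_YL$ and $e_L=\sigma_L-ML$. We drop the subscript when $L=\Lambda$. By adjunction and \eqref{eq:noether},
\begin{gather*}
L^2=d_L^2/\kappa=d_L+2g_L-2+\sigma_L,\qquad e=d-2g+2,\\
0<2g-2+\sigma<d<2\kappa,\qquad\sum\gamma_y=9-\kappa .
\end{gather*}
Let $\gamma_{\rm out}=9-\kappa-\sum(n-1)$ be the contribution of the points outside $\Lambda$. It must be a sum of a nonnegative integer and some numbers $\gamma(r)$. We call any other value \emph{impossible}.

A singular point of $\Lambda$ is formally $y^2=x^l$, and its $\delta$-invariant is $\lfloor l/2\rfloor$. Call it \emph{wild} if $p\mid l$, and \emph{tame} otherwise. For a component $L$, let $\bar g_L$ be its geometric genus, $\beta_L$ the number of its branches at tame points, and $w_L$ the number of its wild cusps. The second part of the next lemma is a form of the Camacho--Sad formula \cite{CS}.

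\begin{lemma}\label{lem:field}
Let $L$ be a component of $\Lambda$ on which all orders $n$ are prime to $p$. Then
\[
e_L\le2-2\bar g_L-\beta_L+w_L .
\]
Suppose that equality holds and that $L$ contains no node of $\Lambda$. Then $L^2$ is congruent modulo $p$ to the sum, over the $\beta_L$ branches, of $2l$ for odd $l$ and $l/2$ for even $l$.
\end{lemma}

\begin{proof}
We use only $L^2\ge0$ and $ML<0$, and not $\rho(Y)=1$. Near $L$ we treat $Y$ as an orbifold, working on smooth covers of the $A_{n-1}$-points. Remove the divisorial zeros of $\theta$ on $Y$. We get a section $\xi$ of $T_Y(-\log\Lambda)\otimes\cO(Q)$ with $Q\le M$, so $QL\le ML<0$. For a local equation $f$ of $L$, write $\xi(f)=hf$.

If the vector field $\xi|_L$ were zero, then $h|_L$ would be nonzero and independent of $f$. It would be a section of $\cO(Q)|_L$, contradicting $QL<0$. So on the normalization of $L$, the field $\xi$ is a nonzero rational section of an orbifold line bundle of degree
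\[
2-2\bar g_L-\sigma_L+QL\le2-2\bar g_L-e_L .
\]
It is regular on smooth branches. At a cusp it has at most a simple pole, since $x=\tau^2$ there and $\xi(x)$ is regular. At a tame point, $T_Y(-\log\Lambda)$ is generated by
\[
2x\partial_x+ly\partial_y\quad\text{and}\quad2y\partial_x+lx^{l-1}\partial_y .
\]
Both vanish at the origin of each normalized branch. This proves the inequality.

The local $1$-forms $\alpha$ on the normalization defined by $\alpha(\xi)=h$ change by $du/u$ when $f$ is multiplied by a unit $u$. So they define a rational connection on the normal bundle of $L$, and the sum of their residues is $L^2$ modulo $p$. In the case of equality, $\xi|_L$ has simple zeros at the $\beta_L$ branches and no other zeros. For $l\ge3$ only the first generator contributes to the residue, and it gives $2l$ or $l/2$.
\end{proof}

We finish the proof of Theorem~\ref{thm:lift} in five steps.

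\smallskip
\emph{Step 1: large degrees.} If $d\ge13$, then $\sum\gamma_y<\frac52$. So $6\Lambda^2\in\bZ$ and
\begin{equation}\label{eq:kappa}
\kappa\in\{9,\ 8,\ 7,\ \tfrac{25}3,\ \tfrac{23}3,\ \tfrac{22}3,\ \tfrac{20}3,\ \tfrac{37}5,\ \tfrac{101}{15}\}.
\end{equation}
Since $\Lambda^2=d^2/\kappa$ and $d<2\kappa$, we get
\begin{equation}\label{eq:large}
(\kappa,d,g,e)=(9,15,6,5),\quad(8,14,6,4)\quad\text{or}\quad(\tfrac{25}3,15,7,3).
\end{equation}
So for any $d$ we have $g\le7$ and $\Lambda^2\le27$. Distinct components satisfy $LL'\le\Lambda^2/4<7$.

Hence a wild point has $l=p\le13$, or it has $l=14$, $p=7$ and both branches on one component $L$. In the second case $g_L=7$, so $d_L\ge13$ and $\kappa=\frac{25}3$. Then $L^2\in\bZ$ gives $L=\Lambda$, and $e=3$ contradicts Lemma~\ref{lem:field}. So every wild point is a cusp $y^2=x^p$.

\smallskip
\emph{Step 2: no point has $n=7$.} Otherwise $7$ divides the denominator of $\Lambda^2$, and so the numerator of $\kappa$. Also $\kappa+6$ is in the list \eqref{eq:kappa}. Thus $\kappa=\frac73$ or $\frac75$, and $\sigma=\frac67$. It follows that $(d,g,e)$ is $(3,1,3)$, $(4,2,2)$ or $(2,1,2)$. A component missing the point would have $7\mid d_L$, so $\Lambda$ is irreducible. It has no wild points, since $g\le2$.

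Resolve the $A_6$-point minimally and add its chain to $\Lambda$. The proof of Lemma~\ref{lem:field} applies to the strict transform $L$ of $\Lambda$, for which now $L^2>0$ and $e_L=-ML=e-1\ge1$. But the new node and $g\ge1$ give $2\bar g_L+\beta_L\ge2$, a contradiction.

\smallskip
\emph{Step 3: raising the coefficients.} Let $N\ge7$ be odd. Suppose that $n\le\frac{N+1}2$ at all singular points of $Y$ on $\Lambda$, and that $\delta\le\frac{N-1}2$ at all singular points of each component of $\Lambda$. Let $\Theta\ge0$ be supported on $\Lambda$. Assume that its coefficients are at most $b=\frac{N+1}{2N}$, with equality on singular components, and that any two of them have sum at most $1$. We claim that $\Theta$ satisfies the conditions on log discrepancies in Lemma~\ref{lem:compare}, with $a=1-b\ge\frac37$.

Take the minimal resolution of $Y$, and blow up singular points of the components until each is smooth. Call the result $\widehat Y$. In the crepant pullback of $\Theta$, the $i$-th curve over a double point has coefficient $i/N\le1-b$. The curves over an $A_{n-1}$-point of $\Lambda$ have coefficients at most $b(1-\frac1n)\le1-b$. Those over other singular points have coefficients less than $\frac12$. So this boundary is effective and has multiplicity at most $1$ everywhere, and the pair is canonical.

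The exceptional curves of $\widehat Y\to Y$ have $A(\,\cdot\,;Y,\frac12\Lambda)\le1$. So every $\varphi$-exceptional curve not contained in $E$ is exceptional over $\widehat Y$, and the claim follows. If $K_Y+\Theta$ is nef, then Lemma~\ref{lem:compare}(1) also gives $B=0$, since $a/42\ge\frac1{98}$.

\smallskip
\emph{Step 4: a component $L$ with $w_L=0$.} We have $\sigma_L<e_L\le2-2\bar g_L-\beta_L$. If $\beta_L=0$, then $L=\Lambda$ is smooth and $2g-2+\sigma<0$, which is false. So $\beta_L=e_L=1$, $\bar g_L=0$, and $\sigma_L=1-\frac1n$ for some $1\le n\le9$. Equality holds in Lemma~\ref{lem:field}.

Suppose that the branch is a cusp. Then $L=\Lambda$, $d=2g-1$, $l=d+2$ and $L^2=2d-\frac1n$. The congruence gives $p\mid4n+1$, so $n\in\{3,4,5,8,9\}$. The denominator of $\kappa=d^2n/(2dn-1)$ is $2dn-1$, and $0\le\gamma_{\rm out}<10-n-\frac d2$. For $d=3,5,\dots$ the possible denominators are
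\begin{gather*}
17,29,41,53,65,77\quad(n=3);\qquad23,39,55,71,87\quad(n=4);\\
29,49,69,89\quad(n=5);\qquad47\quad(n=8).
\end{gather*}
Each has a prime power factor $r$ with $\gamma(r)>10-n-\frac d2$. So $d=1$, and $\gamma_{\rm out}=\frac{32}5,\frac{38}7,\frac{40}9,\frac{22}{15},\frac8{17}$ for the five values of $n$. The last four are impossible. The first forces exactly four singular points outside $\Lambda$, all of type $[3,2]$. Then $K_Y$ and the exceptional curves form a rational basis of the unimodular Picard lattice of the minimal resolution, with discriminant $\pm\frac35\cdot3\cdot5^4$. Its absolute value is not a square, a contradiction.

So $L$ is smooth and $\Lambda=L+L'$, the two components meeting at one point with multiplicity $i\le6$. From $ML=-\frac1n$ we get $L^2=i-2-\frac1n$ and $d_L=i-1$. So $i\ge3$. The congruence gives $p\mid2n+1$, so $n\in\{3,5,6,8,9\}$. Since $d_{L'}=id_L/L^2$ is an integer, $n(i-2)-1$ divides $i(i-1)$. This leaves $n=i=3$.

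Then $\kappa=6$, $d_{L'}=9$ and $L'^2=\frac{27}2$. So the only other singular point of $Y$ is an $A_1$-point on $L'$, and $g_{L'}=3$. Step 3 applies to $\Theta=\frac37L+\frac47L'$ with $N=7$. The divisor $7(K_Y+\Theta)$ is Cartier and numerically trivial. Lemma~\ref{lem:compare}(2) gives $v\ge\frac1{6272}$, a contradiction.

\smallskip
\emph{Step 5: every component has a wild cusp.} Then every component has $g_L\ge3$, $d_L\ge5$ and $L^2\ge9$. By Step 1, $\Lambda$ is irreducible. We have $\sum\gamma_y<\frac{13}2$, so all $n\le6$ by Step 2. Let $N$ be the largest of the numbers $2\delta+1$ and $2n-1$, so that $p\le N\le13$. Apply Step 3 to $\Theta=b\Lambda$. The divisor $J=N(K_Y+\Theta)$ is integral, and
\begin{equation}\label{eq:J}
2J\Lambda=4g-4+(N+1)\sigma-(N-1)e .
\end{equation}

Suppose that $J\Lambda>0$. Then $v\ge J^2/N^2\ge1/(N^2R)$, where $R$ is the least common multiple of all the orders $n$ and $r$. The bound on $\sum\gamma_y$ gives $R\le210$. If $N\ge9$, then either some $n\ge5$, or $g\ge5$ and $\sum\gamma_y<\frac92$; in both cases $R\le42$. So $v\ge\frac1{10290}$, a contradiction.

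Hence $J\Lambda\le0$. We combine this with \eqref{eq:J} and Lemma~\ref{lem:field}.
\begin{enumerate}
\item Let $w\ge2$. Then $p=7$, $w=2$, $g\ge6$ and $d\ge11$. So all $n\le4$ and $N=7$. We get $e=4$ and $d\ge14$. By \eqref{eq:large}, $\kappa=8$, the only order is $n=2$, and $J\equiv0$.
\item Let $w=1$ and $g>\frac{p-1}2$. Then $e\le2$, and every $\delta\le g-1$. If $N=2n-1$, we get $n\ge2g-1\ge7$, which is false. So $N=2\delta+1$, and we get $e=2$, $\sigma=0$ and $\delta=g-1=\frac{p-1}2$. Then $\kappa=(p+1)^2/(2p)$. For $p=7,11,13$, the values $\gamma_{\rm out}=\frac{31}7,\frac{27}{11},\frac{19}{13}$ are impossible.
\item Let $w=1$, $g=\frac{p-1}2$ and $e\le2$. We get $e=2$, so $\kappa=(p-1)^2/(2p-4+\sigma)$. If $\sigma=0$, the values $\gamma_{\rm out}=\frac{27}5,\frac{31}9,\frac{27}{11}$ are impossible. Otherwise $p=7$ and there is a single order $n=2$, $5$ or $6$. For $n=6$, the value $\gamma_{\rm out}=\frac{44}{65}$ is impossible. For $n=2$ and $n=5$ we have $J\equiv0$, with $N=7$ and $N=9$.
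\item Let $w=1$, $g=\frac{p-1}2$ and $e=3$. Then $d=p$, so $p\ne13$ by \eqref{eq:large}, and $\sum(n-1)<9-\frac p2$. Equality holds in Lemma~\ref{lem:field}, so $\Lambda^2=2p-3+\sigma$ is zero modulo $p$. For $p=11$ the orders must be $(2,3)$. For $p=7$ they are $(3)$, $(2,4)$ or $(2,3,3)$. Of these, $(3)$ gives the impossible value $\gamma_{\rm out}=\frac{14}5$, and $(2,3,3)$ gives $J\Lambda>0$. In the two remaining cases $N=p$ and $J\equiv0$.
\end{enumerate}
In every surviving case $J\equiv0$, $N\le11$, and each $n$ divides $\frac{N+1}2$. So $J$ is Cartier near $\Lambda$. Lemma~\ref{lem:compare}(2) gives $v\ge\frac37\cdot\frac1{42\cdot12^2}=\frac1{14112}$. This contradiction proves Theorem~\ref{thm:lift}, and with it Theorem~\ref{main}.\qed

\section{Why not all characteristics?}\label{sec:two}

For $p\le5$ there are more wild points than Section~\ref{sec:rank1} handles. For $p\le3$, the curve $E$ may also be tangent to every fiber of a ruling. For $p=2$ this produces a new surface. It was suggested by the supersingular Enriques surface with an automorphism of order $11$ in \cite{KKM}. For del Pezzo surfaces with rulings of this kind, see \cite{PP}.

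\begin{proof}[Proof of Theorem~\ref{two}]
In characteristic $2$, all tangent lines to a smooth conic $Q\subset\bP^2$ pass through one point. Take three of them, $F_1,F_2,F_3$. The boundary
\[
\tfrac9{11}Q+\tfrac7{11}F_1+\tfrac5{11}F_2+\tfrac3{11}F_3
\]
has degree $3$. As in Section~\ref{sec:ex}, the weight of a curve is $11$ times its log discrepancy. So $Q,F_1,F_2,F_3$ have weights $2,4,6,8$.

Blow up the common point of the lines, getting a curve $\Sigma$ of weight $7$. Blow up each tangency twice. The first curves $T_1,T_2,T_3$ have weights $6,8,10$. The second curves $E_1,E_2,E_3$ have weights $1,5,9$, and $E_j$ meets $Q$, $F_j$ and $T_j$. Finally, blow up $F_1\cap\Sigma$, $F_2\cap E_2$ and $E_3\cap Q$, getting three curves of weight $11$. The surface now has Picard rank $11$. Contract the four chains
\begin{gather*}
T_1=[2],\qquad F_1=[3],\qquad(Q,E_2,T_2)=[3,2,2],\\
(F_2,\Sigma,F_3,E_3,T_3)=[3,2,2,2,2].
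\end{gather*}
We get a plt pair $(X',B')$ of Picard rank $1$. Here $B'$ is the image of $E_1$, it has type $(2,3,7)$, and $K_{X'}+\frac{10}{11}B'\equiv0$.

Apply the last paragraph of Section~\ref{sec:ex} with $n=7$. The resulting klt surface $X$ has Picard rank $1$, so $K_X$ is ample, and $K_X^2=\frac1{48983}$ by \eqref{eq:table}. It has exactly three singular points, of orders $11$, $61$ and $73$. In characteristic $2$, the canonical model of the surface of Alexeev and Liu has four singular points \cite[Theorem 6.1]{AL}.
\end{proof}

\begin{thebibliography}{KKM20}
\bibitem[Ale94]{Ale} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994), 779--810.
\bibitem[AL19]{AL} V. Alexeev and W. Liu, \emph{Open surfaces of small volume}, Algebr. Geom. 6 (2019); arXiv:1612.09116.
\bibitem[AM04]{AM} V. Alexeev and S. Mori, \emph{Bounding singular surfaces of general type}, in Algebra, arithmetic and geometry with applications, Springer, 2004, 143--174.
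\bibitem[Bla95]{Bla} R. Blache, \emph{The structure of l.c. surfaces of Kodaira dimension zero, I}, J. Algebraic Geom. 4 (1995).
\bibitem[CS82]{CS} C. Camacho and P. Sad, \emph{Invariant varieties through singularities of holomorphic vector fields}, Ann. of Math. 115 (1982).
\bibitem[CL19]{CL} F. Catanese and B. Li, \emph{Enriques' classification in characteristic $p>0$: the $P_{12}$-theorem}, Nagoya Math. J. 235 (2019).
\bibitem[Com26]{Com} \emph{Complements on log surfaces and threefolds}, preprint, arXiv:2612.26941.
\bibitem[Dol74]{Dol} I. Dolgachev, \emph{Quotient-conical singularities on complex surfaces}, Funct. Anal. Appl. 8 (1974).
\bibitem[KKM20]{KKM} T. Katsura, S. Kond\=o and G. Martin, \emph{Classification of Enriques surfaces with finite automorphism group in characteristic 2}, arXiv:1703.09609.
\bibitem[KN22]{KN} T. Kawakami and M. Nagaoka, \emph{Pathologies and liftability of Du Val del Pezzo surfaces in positive characteristic}, Math. Z. 301 (2022).
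\bibitem[Kol94]{Kol94} J. Koll\'ar, \emph{Log surfaces of general type; some conjectures}, Contemp. Math. 162 (1994).
\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[LL23]{LL23} J. Liu and W. Liu, \emph{The minimal volume of surfaces of log general type with non-empty non-klt locus}, arXiv:2308.14268.
\bibitem[LL26]{LL26} J. Liu and W. Liu, \emph{The minimal volume of stable surfaces of rank one}, arXiv:2605.05641.
\bibitem[LS23]{LS} J. Liu and V. V. Shokurov, \emph{Optimal bounds on surfaces}, arXiv:2305.19248.
\bibitem[Pal19]{Pal} K. Palka, \emph{Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture}, arXiv:1405.5346.
\bibitem[PP25]{PP} K. Palka and T. Pe{\l}ka, \emph{Classification of del Pezzo surfaces of rank one. III. Height 3}, arXiv:2508.13609.
\bibitem[Pe{\l}21]{Pel} T. Pe{\l}ka, \emph{Smooth $\bQ$-homology planes satisfying the Negativity Conjecture}, arXiv:2111.09778.
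\bibitem[Tan14]{Tan} H. Tanaka, \emph{Minimal models and abundance for positive characteristic log surfaces}, Nagoya Math. J. 216 (2014).
\bibitem[Tot24]{Tot} B. Totaro, \emph{Klt varieties with conjecturally minimal volume}, Int. Math. Res. Not. (2024); arXiv:2210.11354.
\bibitem[TW23]{TW} B. Totaro and C. Wang, \emph{Klt varieties of general type with small volume}, arXiv:2104.12200.
\bibitem[Zha91]{Zha} D.-Q. Zhang, \emph{Logarithmic Enriques surfaces}, J. Math. Kyoto Univ. 31 (1991).
\end{thebibliography}
\end{document}
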